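# A converse to Keller's theorem on triangulated orbit categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller proved that suitable orbit categories of derived categories of piecewise hereditary algebras are triangulated. We prove the converse. Let $A$ be a finite-dimensional algebra of finite global dimension and $F$ any autoequivalence of $D^b(\operatorname{mod}A)$ with Hom-finite orbit category. If the orbit category is triangulated, or merely has weak kernels, then $A$ is piecewise hereditary. This proves the conjecture of Amiot and Oppermann on generalized cluster categories and the conjecture of Stai on periodic complexes. It also answers Skowroński's question on gradable modules over trivial extensions.

## 1. Introduction

Let $k$ be a field and $F$ a $k$-linear triangle autoequivalence of a triangulated category $\mathcal D$. As usual, we may assume that $F$ is an automorphism. The *orbit category* $\mathcal D/F$ has the objects of $\mathcal D$ and the morphism spaces $\bigoplus_{l\in\mathbb Z}\operatorname{Hom}_{\mathcal D}(X,F^lY)$.

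By a *hull* of $\mathcal D/F$ we mean a triangulated category $\mathcal C$ with a fully faithful linear functor $\mathcal D/F\to\mathcal C$, such that $\mathcal D\to\mathcal C$ is exact and its image generates $\mathcal C$ as a thick subcategory. Keller [K] constructed a hull when $F$ has a dg lift. The basic question is when $\mathcal D/F$ is itself triangulated.

### Previous results

An algebra $A$ is *piecewise hereditary* if $D^b(\operatorname{mod}A)\simeq D^b(\mathcal H)$ for a hereditary abelian category $\mathcal H$. Extending the root category of Peng and Xiao [PX], Keller [K] proved that for such algebras the orbit category equals its hull. His finiteness hypotheses on $F$ imply that $\mathcal D/F$ is Hom-finite. The converse has been raised in three forms.

* **Cluster categories.** Amiot and Oppermann [AO, Conjecture 1.2] conjectured that the cluster category of a $\tau_2$-finite algebra equals the orbit category only if the algebra is piecewise hereditary. They proved this when the quiver has an oriented cycle, and for connected algebras with a fractionally Calabi–Yau indecomposable object of dimension different from 1.
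* **Periodic complexes.** The hull of $D^b(\operatorname{mod}A)/[n]$ was identified by Stai [S1] and Zhao [Z] in finite global dimension, and by Liu [L] for all noetherian rings. Stai [S1, S2] conjectured that, in finite global dimension, this orbit category is triangulated only if $A$ is piecewise hereditary. He proved this for algebras with an oriented cycle, stably hereditary algebras and gentle one-cycle algebras.
* **Trivial extensions.** Skowroński asked when every module over the trivial extension $A\ltimes A^*$ is gradable; see [AO, Question 1.3].

To my knowledge, all three problems were open in general.

### New results

The *amplitude* of a nonzero complex is the difference between the highest and lowest degrees in which it has cohomology.

**Theorem A.** *Let $A$ be either a finite-dimensional $k$-algebra of finite global dimension, or a smooth and proper dg $k$-algebra with $H^i(A)=0$ for $i>0$. Put $\mathcal D=\operatorname{per}A$. Let $F$ be any $k$-linear triangle autoequivalence of $\mathcal D$ such that $\mathcal D/F$ is Hom-finite. The following are equivalent.*

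* (a) *$\mathcal D$ is triangle equivalent to $D^b(\mathcal H)$ for a hereditary abelian category $\mathcal H$.*
* (b) *The indecomposable objects of $\mathcal D$ have bounded amplitude.*
* (c) *$\mathcal D/F$ has weak kernels.*

*If $\mathcal C$ is a hull of $\mathcal D/F$, they are also equivalent to each of the following.*

* (d) *$\mathcal D/F\to\mathcal C$ is an equivalence.*
* (e) *The additive category $\mathcal D/F$ admits some triangulated structure.*

The main new implication is (c)⇒(b), which needs no dg lift of $F$. For ordinary algebras, (a)⇔(b) is a form of the theorem of Happel and Zacharia [HZ]; see also [ZH]. For Keller's hull, (a)⇒(d) is Keller's theorem. We include short proofs of these implications in the generality stated.

**Corollary B (Amiot–Oppermann conjecture).** *Let $A$ be a $\tau_2$-finite algebra of global dimension at most 2, with cluster category $\mathcal C_A$. The functor $D^b(\operatorname{mod}A)\to\mathcal C_A$ is dense if and only if $A$ is piecewise hereditary.*

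The next two results make no assumption on the global dimension.

**Corollary C (Stai's conjecture, for all algebras).** *Let $A$ be a finite-dimensional algebra and $n\ge1$. The following are equivalent: $D^b(\operatorname{mod}A)/[n]$ admits a triangulated structure; it equals its hull $K_n(\operatorname{Inj}A)^c$ from* [L]*; $A$ is piecewise hereditary.*

**Corollary D (Skowroński's question).** *Let $A$ be a finite-dimensional algebra over an algebraically closed field. Grade $T(A)=A\ltimes A^*$ by placing $A$ in degree 0 and $A^*=\operatorname{Hom}_k(A,k)$ in degree 1. Every finite-dimensional $T(A)$-module is gradable if and only if $A$ is piecewise hereditary.*

### Strategy

Suppose that there are indecomposables of arbitrarily large amplitude. Over a gentle algebra one would find a repeated letter in a long string and close the string up to a band. In general there is no finite alphabet.

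Instead, we show that two indecomposables can be joined end to end at a bounded cost in length. A growth argument then gives an object $N$ that extends both upwards and downwards. Joining these extensions produces an indecomposable that begins with $N$ and ends with $F^nN$. Repeating it periodically yields a morphism with no weak kernel.

## 2. Truncations

Let $\mathcal D$ be as in Theorem A. It is Hom-finite and Krull–Schmidt, and it has a Serre functor. We write $X\mid Y$ if $X$ is isomorphic to a direct summand of $Y$.

The standard t-structure on $\mathcal D$ is bounded, with heart $\operatorname{mod}H^0(A)$. "Simple" will mean simple in this heart. Let $\inf X$ and $\sup X$ be the extreme degrees of cohomology of $X$. Let $|X|$ be the total length of $H^*(X)$; it is subadditive on triangles. Fix $g\ge1$ such that $\operatorname{Hom}(S,S'[m])=0$ for all simples $S,S'$ and all $m>g$.

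Join simples $S,S'$ by an edge if $\operatorname{Hom}(S,S'[m])\ne0$ for some $m$. **Until Section 6 we assume that this graph is connected.**

### Cuts and windows

A *cut* $c$ is a t-structure $(\mathcal D_{\le c},\mathcal D_{>c})$ obtained from the standard one by a triangle autoequivalence. Write $c\le c'$ if $\mathcal D_{\le c}\subseteq\mathcal D_{\le c'}$. Define $c+n$ by $\mathcal D_{\le c+n}=\mathcal D_{\le c}[-n]$. An integer denotes the standard cut at that degree.

Autoequivalences act on cuts, preserving the order and commuting with the addition of integers. Every cut lies between two integers, because there are only finitely many simples. The choice of $g$ gives, for every cut $c$,
$$\operatorname{Hom}(\mathcal D_{>c+g},\mathcal D_{\le c}[j])=0\qquad(j\ge0).\tag{1}$$

The truncations of $X$ are denoted $X_{\le c}$ and $X_{>c}$. A *window* is a pair $\omega=(c,c']$ with $c\le c'$. It is *wide* if $c+g\le c'$. Put
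$$X_\omega=(X_{\le c'})_{>c}\cong(X_{>c})_{\le c'},\qquad \mathcal D_\omega=\mathcal D_{>c}\cap\mathcal D_{\le c'}.$$
Truncations are additive functors. For nested windows $\omega\subseteq\omega'$ we use the usual canonical isomorphism $(X_{\omega'})_\omega\cong X_\omega$. We need two further standard facts.

**(T)** The functor $(-)_{\le c}$ inverts every morphism with cone in $\mathcal D_{>c}$. The functor $(-)_{>c}$ inverts every morphism with cone in $\mathcal D_{\le c}[1]$. Hence $(-)_{(c,c']}$ inverts every morphism with cone $L^-\oplus L^+$, where $L^-\in\mathcal D_{\le c}[1]$ and $L^+\in\mathcal D_{>c'}$. Indeed, such a morphism is a composite of one with cone $L^+$ and one with cone $L^-$.

**(W)** For $X\in\mathcal D$ and $a\in\mathbb Z$ there is a morphism $U\to X$ with cone in $\mathcal D_{\le a-1}$ such that $\operatorname{Hom}(U,\mathcal D_{\le a-1})=0$. For an ordinary algebra, take the terms of degree at least $a$ in a bounded complex of projectives representing $X$. In the dg case, use the co-t-structure of the silting object $A$ [AI].

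**Lemma 2.1.** *Let $Y\to E\to X\to Y[1]$ be a non-split triangle with $X,Y$ indecomposable. Every nonzero summand $E_0$ of $E$ satisfies $\operatorname{Hom}(Y,E_0)\ne0\ne\operatorname{Hom}(E_0,X)$.*

*Proof.* If $E_0\to X$ is zero, the inclusion of $E_0$ factors through $Y$. Then $E_0\cong Y$ and $Y\to E$ is a split monomorphism, a contradiction. The other assertion is dual. ∎

A *chain* is a sequence of nonzero morphisms $X_0\to X_1\to\dots\to X_s$ between indecomposables. Composites are allowed to vanish.

If $S\not\cong S'$ are simple and $S\to S'[m]$ is nonzero, Lemma 2.1 applied to its cone gives a chain from $S'[m]$ to $S[1]$. By connectedness, *there is a chain from any simple to some shift of any other simple.*

**Lemma 2.2.** *Let $X$ be indecomposable and $t$ an integer with $\inf X\le t<\sup X$. Every nonzero summand of $X_{\le t}$ has $\sup>t-g$. Every nonzero summand of $X_{>t}$ has $\inf\le t+g$. In particular, consecutive degrees in which $X$ has cohomology differ by at most $g$.*

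*Proof.* Suppose that a nonzero summand $Y$ of $X_{\le t}$ lies in $\mathcal D_{\le t-g}$. By (1), $\operatorname{Hom}(X_{>t},Y[1])=0$. So the projection $X_{\le t}\to Y$ extends to $X$, and $Y\mid X$. This is impossible since $\sup X>t$. The second assertion is dual. For the last, take $t$ to be one less than the larger degree. ∎

**Lemma 2.3 (gluing).** *Let $(c,c']$ be wide. Let $Y\in\mathcal D_{\le c'}$ and $X\in\mathcal D_{>c}$, with given identifications $Y_{>c}=Q=X_{\le c'}$. There is an object $Z$ with isomorphisms $Z_{\le c'}\cong Y$ and $Z_{>c}\cong X$ that induce the same isomorphism $Z_{(c,c']}\cong Q$.*

*Proof.* Put $L=Y_{\le c}$. By (1), $\operatorname{Hom}(X_{>c'},L[2])=0$. Hence the connecting map $Q\to L[1]$ of $Y$ extends along $Q\to X$. Complete the extension to a triangle $L\to Z\to X\to L[1]$. This identifies $Z_{\le c}=L$ and $Z_{>c}=X$.

Complete $\mathrm{id}_L$ and $Q\to X$ to a morphism of triangles. The resulting map $Y\to Z$ induces the identity on $L$ and on $Q$. It therefore induces an isomorphism $Y\to Z_{\le c'}$. ∎

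Call an autoequivalence $F$ *ascending* if, for every integer $t$, the cut $F^l0$ satisfies $F^l0\ge t$ for $l\gg0$. Then also $F^l0\le t$ for $l\ll0$.

**Lemma 2.4.** *If $\mathcal D/F$ is Hom-finite, then $F$ or $F^{-1}$ is ascending.*

*Proof.* We have $H^j(F^lS)=\operatorname{Hom}(A[-j],F^lS)$. So there is $l\ne0$ such that $F^lS$ has no cohomology in $[-g,g]$ for any simple $S$. By Lemma 2.2, each $F^lS$ lies in $\mathcal D_{>g}$ or in $\mathcal D_{\le-g-1}$.

A nonzero map $S\to S'[m]$ has $0\le m\le g$. By (1) and the t-structure axioms, $F^lS$ and $F^lS'$ must then lie on the same side. By connectedness, all the $F^lS$ lie on the same side. Thus $F^l0\ge1$ or $F^{-l}0\ge1$, and the claim follows by iteration. ∎

## 3. Linking two indecomposables

Suppose that an indecomposable $Y$ has one feature, an indecomposable $X$ has another, and $\operatorname{Hom}(Y,X)\ne0$. The next lemma produces a single indecomposable with both features. The cone of a map $Y\to X$ need not suffice, since it may decompose.

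**Lemma 3.1 (linking).** *Let $\Phi,\Psi$ be additive functors from $\mathcal D$ to Krull–Schmidt categories. Let $Y,X$ be indecomposable with $\operatorname{Hom}(Y,X)\ne0$, and let $N\mid\Phi Y$ and $N'\mid\Psi X$ be indecomposable. Define*
$$\begin{aligned}\mathcal Y&=\{Y'\text{ indecomposable}:\ |Y'|\le|Y|,\ \ N\mid\Phi Y'\mid\Phi Y\},\\ \mathcal X&=\{X'\text{ indecomposable}:\ |X'|\le|X|,\ \ N'\mid\Psi X'\mid\Psi X\}.\end{aligned}$$
*Assume that $\Phi$ inverts all morphisms with cone in $\mathcal X$, and that $\Psi$ inverts all morphisms with cone in $\mathcal Y[1]$. Then there are an indecomposable $J$ and $\varepsilon\in\{0,1\}$ with*
$$|J|\le|X|+|Y|,\qquad N\mid\Phi J\mid\Phi Y,\qquad N'\mid\Psi(J[\varepsilon])\mid\Psi X.$$

*Proof.* Choose a nonzero map $h:Y'\to X'$ with $Y'\in\mathcal Y$, $X'\in\mathcal X$ and $|Y'|+|X'|$ minimal. Let $Z$ be its cone. The hypotheses give $\Phi(Z[-1])\cong\Phi Y'$ and $\Psi Z\cong\Psi X'$.

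If an indecomposable summand $Z_0$ of $Z$ satisfies both $N\mid\Phi(Z_0[-1])$ and $N'\mid\Psi Z_0$, take $J=Z_0[-1]$ and $\varepsilon=1$. Otherwise we can write
$$Z=Z_1\oplus Z_2,\qquad N\mid\Phi(Z_1[-1]),\qquad N'\mid\Psi Z_2.$$

Let $p_i:X'\to Z_i$ be the components of $X'\to Z$, and form triangles
$$Z_i[-1]\xrightarrow{\partial_i}E_i\xrightarrow{q_i}X'\xrightarrow{p_i}Z_i.$$
Apply the octahedral axiom to the diagonal $X'\to X'\oplus X'$ followed by $p_1\oplus p_2$. This gives a triangle
$$Y'\xrightarrow{\ u=(u_1,u_2)\ }E_1\oplus E_2\xrightarrow{\ (q_1,-q_2)\ }X'\longrightarrow Y'[1]\tag{2}$$
such that $q_iu_i=h$, and such that the composite $Z[-1]\to Y'\to E_1\oplus E_2$ is $\partial_1\oplus\partial_2$ up to sign.

Both arrows of this composite have cone $X'$, so $\Phi$ inverts them. Hence $\Phi E_1\cong\Phi(Z_1[-1])$. Likewise $\Psi$ inverts both arrows of $E_1\oplus E_2\to X'\to Z_1\oplus Z_2$. This composite is antidiagonal because $p_iq_i=0$. Hence $\Psi E_1\cong\Psi Z_2$.

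So $E_1$ has indecomposable summands $Y''$ and $X''$ with
$$N\mid\Phi Y''\mid\Phi Y,\qquad N'\mid\Psi X''\mid\Psi X.$$
If $Y''\cong X''$, take $J=Y''$ and $\varepsilon=0$.

Otherwise $Y''\oplus X''\mid E_1$. Also $E_2\ne0$, since $h$ factors through it. The middle term of (2) then has at least three indecomposable summands. Thus (2) does not split, and
$$|Y''|+|X''|<|Y'|+|X'|.$$
By Lemma 2.1 there are nonzero maps $Y''\to X'$ and $Y'\to X''$. If $|Y''|<|Y'|$, the first contradicts the minimality of $h$. If not, then $|X''|<|X'|$, and the second does. ∎

As a first application we prove (b)⇒(a). The use of chains to detect hereditary categories comes from Ringel and from Happel–Zacharia; see [CR, HZ].

**Proposition 3.2.** *If all indecomposables have amplitude at most $w$, then condition* (a) *holds.*

*Proof.* We claim that a chain $X_0\to X_1\to X_2\to X_3$ can be replaced by a chain $X_0\to J\to X_3[-\varepsilon]$ with $\varepsilon\in\{0,1\}$. Use the notation of Lemma 3.1 with
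$$Y=X_1,\quad X=X_2,\quad\Phi=\operatorname{Hom}(X_0,-),\quad\Psi=\operatorname{Hom}(-,X_3)^*,\quad N=N'=k.$$
If $\Phi(X'[-\varepsilon])\ne0$ for some $X'\in\mathcal X$ and $\varepsilon\in\{0,1\}$, take $J=X'[-\varepsilon]$. If $\Psi(Y'[\varepsilon])\ne0$ for some $Y'\in\mathcal Y$ and $\varepsilon\in\{0,1\}$, take $J=Y'$. Otherwise the hypotheses of Lemma 3.1 hold, and it provides $J$.

Fix a simple $S$, and let $Y$ be indecomposable. Some shifted simple maps nontrivially to $Y$, so there is a chain from $S$ to some $Y[n]$. By the claim, any such chain yields a chain $S\to J\to Y[n-r]$ with $r\ge0$. A nonzero map $V\to V'$ forces $\inf V'\le\sup V$. Hence $n\ge\inf Y-2w$, so there is a least such $n$. Call it $n(Y)$.

Let $\mathcal H$ be the additive closure of the indecomposables with $n(Y)=0$. Every indecomposable is a shift of an object of $\mathcal H$, and $\operatorname{Hom}(\mathcal H,\mathcal H[m])=0$ for $m<0$. By [CR, Theorems 2.3 and 3.3], an algebraic triangulated category with such a subcategory is triangle equivalent to the bounded derived category of a hereditary abelian category. ∎

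## 4. Necks and bridges

A *neck* is an indecomposable object $N\in\mathcal D_{(a,b]}$ together with a wide window $(a,b]$.

* An *upper arm* of $N$ is an indecomposable $Y\in\mathcal D_{>a}$ with $N\mid Y_{\le b}$.
* A *lower arm* of $N$ is an indecomposable $X\in\mathcal D_{\le b}$ with $N\mid X_{>a}$.
* Let $N'$ be a neck with window $(a',b']$, where $b\le a'$. A *bridge* from $N$ to $N'$ is an object that is both an upper arm of $N$ and a lower arm of $N'$.

Autoequivalences transport necks, with their windows, as well as arms and bridges. In particular, the neck $N[r]$ has window $(a-r,b-r]$.

### Bridges compose

**Lemma 4.1.** *Let $K$ be indecomposable, $\omega$ a window, and $N$ an indecomposable summand of $K_\omega$.*

1. *There is a decomposition $K_\omega=N\oplus R$ whose inclusion $\iota:N\to K_\omega$ and projection $\pi:K_\omega\to N$ make $\pi\rho_\omega\iota$ non-invertible for every $\rho\in\operatorname{rad}\operatorname{End}K$. We call such a decomposition* adapted.
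2. *Suppose that $\omega\subseteq\omega'$ and $Z_{\omega'}=K\oplus E$ with $K\nmid E$. Regard adapted maps $\iota,\pi$ as maps $N\to Z_\omega\to N$ through $Z_\omega=K_\omega\oplus E_\omega$. For every idempotent $e\in\operatorname{End}Z$, with image $eZ$,*
$$K\mid(eZ)_{\omega'}\iff\pi e_\omega\iota\text{ is invertible}.$$

*Proof.* (1) The ideal $\mathfrak r=\operatorname{rad}\operatorname{End}K$ is nilpotent. Choose $s\ge0$ maximal such that some split monomorphism $\iota:N\to K_\omega$ has the form $\sigma_\omega\iota_0$ with $\sigma\in\mathfrak r^s$. Let $\pi$ be a retraction of $\iota$. For $\rho\in\mathfrak r$, maximality shows that $\rho_\omega\iota$ is not a split monomorphism. So $\pi\rho_\omega\iota$ is not invertible.

(2) Since $K\nmid E$, taking the $(K,K)$-entry defines a ring homomorphism from $\operatorname{End}(K\oplus E)$ to the division ring $\operatorname{End}(K)/\mathfrak r$. So the $(K,K)$-entry of $e_{\omega'}$ is $1+\rho$ or $\rho$, with $\rho\in\mathfrak r$.

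In the first case, $K\mid(eZ)_{\omega'}$ and $\pi e_\omega\iota=1+\pi\rho_\omega\iota$ is invertible. In the second case, $K\mid((1-e)Z)_{\omega'}$. As $K$ has multiplicity one, $K\nmid(eZ)_{\omega'}$. Also $\pi e_\omega\iota=\pi\rho_\omega\iota$ is not invertible. ∎

**Lemma 4.2.** *If there are bridges from $N_0$ to $N_1$ and from $N_1$ to $N_2$, then there is a bridge from $N_0$ to $N_2$.*

*Proof.* Call the given bridges $K^-$ and $K^+$, and let $(a_i,b_i]$ be the window of $N_i$. Choose adapted decompositions
$$K^-_{>a_1}=N_1\oplus R^-,\qquad K^+_{\le b_1}=N_1\oplus R^+.$$
By Lemma 2.3, glue $K^-\oplus R^+$ to $K^+\oplus R^-$ along $N_1\oplus R^-\oplus R^+$. The result $Z$ lies in $\mathcal D_{(a_0,b_2]}$.

Neither bridge lies in $\mathcal D_{(a_1,b_1]}$, so $K^-\nmid R^+$ and $K^+\nmid R^-$. Choose an indecomposable summand $eZ$ of $Z$ with $K^-\mid(eZ)_{\le b_1}$. Apply Lemma 4.1(2) on both sides, with the same maps $\iota,\pi$. It gives $K^+\mid(eZ)_{>a_1}$. So $eZ$ is the required bridge. ∎

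### Arms can be joined

Fix an integer $\kappa\ge1$ with the following property. For any simples $S,S'$ there is a chain
$$S=T_1\to\dots\to T_s=S'[n]\tag{3}$$
with $\sum|T_i|\le\kappa$ and with the cohomology of every $T_i$ in degrees $[-\kappa,\kappa]$. In particular $s\le\kappa$ and $|n|\le\kappa$. Put
$$C=4(g+1)(\kappa+1).$$

**Lemma 4.3.** *Let $N,N'$ be necks with windows $(a,b]$ and $(a',b']$. Let $t$ be an integer with $b\le t-C$ and $t+C\le a'$. Suppose that $N$ has an upper arm $Y$ with $\sup Y\ge t$, and that $N'$ has a lower arm $X$ with $\inf X\le t$. Then, for some $r$ with $|r|\le C$, there is a bridge $J$ from $N$ to $N'[r]$ with $|J|\le|X|+|Y|+C$.*

*Proof.* **Step 1: minimal arms.** Let $Y_0$ have minimal length among the upper arms of $N$ with $\sup>t-g$. We claim that, for every integer $j\ge0$ and every upper arm $Y'$ of $N$,
$$|Y'|\le|Y_0|+j\quad\Longrightarrow\quad\sup Y'\le t+gj.\tag{4}$$

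Suppose that $\sup Y'>t$. Some indecomposable summand of $Y'_{\le t}$ is an upper arm of $N$, and it has $\sup>t-g$ by Lemma 2.2. Hence $|Y'_{\le t}|\ge|Y_0|$, so $|Y'_{>t}|\le j$. The last assertion of Lemma 2.2 now gives (4).

Dually, let $X_0$ have minimal length among the lower arms of $N'$ with $\inf<t+g$. For every lower arm $X'$ of $N'$,
$$|X'|\le|X_0|\quad\Longrightarrow\quad\inf X'\ge t.\tag{5}$$
Put $y=\sup Y_0$ and $x=\inf X_0$. Then $t-g<y\le t\le x<t+g$. Also $|Y_0|\le|Y|$ and $|X_0|\le|X|$.

**Step 2: a nonzero map between arms.** There are nonzero maps $Y_0\to S[-y]$ and $S'[-x]\to X_0$ with $S,S'$ simple. Using (3), we get a chain
$$Y_0\to T_1[-y]\to\dots\to T_s[-y]\to X_0[r_0],\qquad r_0=x-y+n.$$
Every term after $Y_0$ has $\inf>t-g-\kappa$.

Consider any chain $P\to T\to T'$ in which $P$ is an upper arm of $N$, $|T|\le\kappa$ and $\inf T'>t-g-\kappa$. We claim that there is an upper arm $P'$ of $N$ with
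$$|P'|\le|P|+|T|,\qquad\operatorname{Hom}(P',T'[-\varepsilon])\ne0\quad\text{for some }\varepsilon\in\{0,1\}.$$

Use the notation of Lemma 3.1 for $P\to T$, with $\Phi=(-)_{\le b}$ and $\Psi=\operatorname{Hom}(-,T')^*$, and with the summands $N$ and $k$. The members of $\mathcal Y$ are upper arms of $N$.

A member of $\mathcal X$ maps nontrivially to $T'$ and has amplitude at most $g\kappa$. Its infimum therefore exceeds $t-g-\kappa-g\kappa\ge t-C$. So $\mathcal X\subseteq\mathcal D_{>b}$, and the hypothesis on $\Phi$ holds by (T).

If $\operatorname{Hom}(P'[\varepsilon],T')\ne0$ for some $P'\in\mathcal Y$ and $\varepsilon\in\{0,1\}$, the claim holds. Otherwise the hypothesis on $\Psi$ holds, and Lemma 3.1 gives the claim.

Apply the claim $s$ times, each time shifting the rest of the chain by $[-\varepsilon]$. These shifts do not decrease any infimum. We obtain an upper arm $Y_1$ of $N$ and an integer $r_1$ with
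$$|Y_1|\le|Y_0|+\kappa,\qquad\operatorname{Hom}(Y_1,X_0[r_1])\ne0,\qquad|r_1|\le2g+2\kappa.$$

**Step 3: the bridge.** Apply Lemma 3.1 to $Y_1\to X_0[r_1]$, with the summands $N,N'$ and the functors
$$\Phi Z=Z_{\le b},\qquad\Psi Z=(Z[-r_1])_{>a'}.$$
By (5), the members of $\mathcal X$ have $\inf\ge t-r_1>t-C$, so they lie in $\mathcal D_{>b}$. By (4), every $Y'\in\mathcal Y$ satisfies
$$\sup(Y'[-r_1])\le t+g\kappa+r_1\le t+C,$$
so $Y'[-r_1]\in\mathcal D_{\le a'}$. Both hypotheses of Lemma 3.1 now follow from (T).

The resulting $J$ is an upper arm of $N$, and $J[\varepsilon-r_1]$ is a lower arm of $N'$. Put $r=r_1-\varepsilon$. Then $|r|\le C$ and $b\le a'-r$. So $J$ is a bridge from $N$ to $N'[r]$, and $|J|\le|X|+|Y|+\kappa$. ∎

### A neck with two long arms

A truncation of a long indecomposable usually decomposes. The summands that extend upwards may differ from those that extend downwards. A growth argument shows that this cannot always happen.

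**Lemma 4.4.** *Suppose that the indecomposables have unbounded amplitude. Then there is a neck with integer window $(a,b]$ that has an upper arm with $\sup\ge b+C$ and a lower arm with $\inf\le a-C$.*

*Proof.* Let $\ell(w)$ be the least length of an indecomposable of amplitude at least $w$. We first show that
$$\ell(2w-2C)\le2\ell(w)+C\qquad(w\ge C+g).\tag{6}$$
Take an indecomposable realizing $\ell(w)$, and let $Y,X$ be its shifts with $\inf Y=-w$ and $\sup X=w$. Then $Y$ is an upper arm of a neck with window $(-w-1,-w-1+g]$, and $X$ is a lower arm of a neck with window $(w-g,w]$. Lemma 4.3 with $t=0$ gives a bridge of length at most $2\ell(w)+C$. Its amplitude is at least $2w-2g-C\ge2w-2C$. This proves (6).

Now suppose that the lemma is false. We show that
$$\ell(w+3C)\ge2\ell(w)\qquad(w\ge0).\tag{7}$$
Let $M$ realize $\ell(w+3C)$. Put $a=\inf M+C$ and $b=\sup M-C$, so that $b-a\ge w+2g$.

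Choose an indecomposable summand $Y$ of $M_{>a}$ with $\sup Y=b+C$. By Lemma 2.2, $\inf Y\le a+g$. Choose an indecomposable summand $N$ of $Y_{\le b}$ with $\inf N\le a+g$. By Lemma 2.2 again, $\sup N>b-g$. So $N$ is a summand of $M_{(a,b]}$ of amplitude at least $w$, and it has an upper arm with $\sup=b+C$.

Dually, $M_{(a,b]}$ has an indecomposable summand $N'$ of amplitude at least $w$ that has a lower arm with $\inf=a-C$. Our supposition forces $N\not\cong N'$. Therefore $|M|\ge|N|+|N'|\ge2\ell(w)$, proving (7).

Take $w=2C+3Cj$, so that $2w-2C=w+3Cj$. Then (6) and (7) give $2^j\ell(w)\le(C+2)\ell(w)$. This is false for large $j$. ∎

**Proposition 4.5.** *Suppose that the indecomposables have unbounded amplitude and that $F$ is ascending. Then there are a neck $N$ with integer window, an integer $p\ge1$, and a bridge from $N$ to $F^pN$.*

*Proof.* Take $N$ and $(a,b]$ from Lemma 4.4, and put $t=b+C$. Let $\Gamma\subseteq\mathbb Z^2$ be the set of pairs $(n,r)$ for which there is a bridge from $N$ to $F^nN[r]$. By transport of bridges and Lemma 4.2, $\Gamma$ is closed under addition.

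Apply Lemma 4.3 to $N$ and $N'=N[-(b-a+2C)]$. It gives $(0,-d)\in\Gamma$ for some $d>0$. Hence there are bridges from $N[md]$ to $N$ for all $m\ge1$. So $N$ has lower arms with arbitrarily small infimum. The same holds for the image of $N$ under any autoequivalence, since every cut lies between two integers.

Choose $n\ge1$ with $F^na-C-1\ge t+C$. Lemma 4.3 now applies to $N$ and $N'=F^nN[C+1]$. It gives $(n,r)\in\Gamma$ for some $r\ge1$. Finally,
$$(nd,0)=d\,(n,r)+r\,(0,-d)\in\Gamma.\qquad∎$$

## 5. A morphism with no weak kernel

**Proposition 5.1.** *Let $G$ be an ascending autoequivalence and $N$ a neck with integer window $(a,b]$. If there is a bridge $K$ from $N$ to $GN$, then $\mathcal D/G$ does not have weak kernels.*

*Proof.* **Step 1: matching the two ends.** By the definition of a bridge, $a+g\le b\le Ga$. Choose adapted decompositions
$$K_{\le b}=N\oplus R,\qquad K_{>Ga}=GN\oplus GR'.$$
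Put $\widetilde K=K\oplus R'\oplus GR$ and $Q=N\oplus R\oplus R'$. Then
$$\widetilde K\in\mathcal D_{(a,Gb]},\qquad\widetilde K_{\le b}=Q,\qquad\widetilde K_{>Ga}=GQ,\qquad K\nmid R'\oplus GR.$$

**Step 2: the morphism.** Apply (W) to obtain $U\to G^{-1}\widetilde K$. Then $U\in\mathcal D_{\le b}$, and by (T) this map identifies $U_{>a}$ with $Q$. Use Lemma 2.3 to glue $U$ and $\widetilde K$ along $Q$. This gives an object $V$ with $V_{\le b}=U$ and $V_{>a}=\widetilde K$. Let $\alpha:U\to V$ be the canonical map.

The map $GU\to\widetilde K$ lifts to a map $\beta:GU\to V$, because $V_{\le a}[1]\in\mathcal D_{\le Ga-1}$. By the octahedral axiom, the cone of $\beta$ is an extension of the cone of $GU\to\widetilde K$ by $V_{\le a}$. Both lie in $\mathcal D_{\le Ga-1}$. Thus
$$\operatorname{cone}\alpha\in\mathcal D_{>b},\qquad\operatorname{cone}\beta\in\mathcal D_{\le Ga}[1].\tag{8}$$
On the window $(a,b]$, the map $\alpha$ induces the identity of $Q$. On $(Ga,Gb]$, the map $\beta$ induces the identity of $GQ$.

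Let $f:GU\to V$ be the morphism of $\mathcal D/G$ with components $\beta$ and $-G\alpha$. We shall show that it has no weak kernel.

For an integer interval $I=[p,q]$, put
$$U_I=\bigoplus_{p<l\le q}G^lU,\qquad V_I=\bigoplus_{p\le l\le q}G^lV.$$
Let $f_I:U_I\to V_I$ have components $G^{l-1}\beta:G^lU\to G^{l-1}V$ and $-G^l\alpha:G^lU\to G^lV$. Form a triangle in $\mathcal D$,
$$W_I[-1]\xrightarrow{\delta_I}U_I\xrightarrow{f_I}V_I\xrightarrow{(v_l)}W_I.$$

**Step 3: a long indecomposable.** Put $\omega_l=(G^la,G^{l+1}b]$. We claim that, for $l\in I$, the map $v_l$ induces an isomorphism
$$G^l\widetilde K=(G^lV)_{\omega_l}\xrightarrow{\ \sim\ }(W_I)_{\omega_l}.\tag{9}$$

The cone of $v_l$ is isomorphic to the cone of $U_I\to\bigoplus_{j\ne l}G^jV$. This last map is the direct sum of two triangular matrices. One has the diagonal entries $G^{j-1}\beta$ for $p<j\le l$. The other has the diagonal entries $-G^j\alpha$ for $l<j\le q$. By (8), their cones lie in $\mathcal D_{\le G^la}[1]$ and $\mathcal D_{>G^{l+1}b}$ respectively. So (9) follows from (T).

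We also have $v_{l-1}\circ G^{l-1}\beta=v_l\circ G^l\alpha$. Hence the isomorphisms (9) for $l-1$ and $l$ give the same identification with $G^lQ$ on the overlap $(G^la,G^lb]$. The inclusion and projection of its summand $G^lN$ are adapted for both $G^{l-1}K$ and $G^lK$.

Take $I=[0,m]$, and put $\Omega=(a,G^{m+1}b]$ and $Z=(W_I)_\Omega$. For every idempotent $e$ of $Z$ and $1\le l\le m$, Lemma 4.1(2) gives
$$G^{l-1}K\mid(eZ)_{\omega_{l-1}}\iff G^lK\mid(eZ)_{\omega_l}.$$
Choose an indecomposable summand $Z_0$ of $Z$ with $K\mid(Z_0)_{\omega_0}$. Then $G^mK\mid(Z_0)_{\omega_m}$. In particular,
$$(Z_0)_{\le b}\ne0,\qquad(Z_0)_{>G^ma}\ne0.\tag{10}$$

**Step 4: a weak kernel would bound $m$.** Suppose that $T\to GU$ is a weak kernel of $f$ in $\mathcal D/G$. Put $B=T[1]\oplus V$; this object does not depend on $m$.

The components of $\delta_I$ define a morphism $W_I[-1]\to GU$ in $\mathcal D/G$ that is killed by $f$. So it factors through $T$. Morphisms in $\mathcal D/G$ have finitely many components. Hence there are an interval $I'\supseteq I$, a finite direct sum $T'$ of objects $G^lT$, and maps in $\mathcal D$
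$$W_I[-1]\xrightarrow{\lambda}T'\xrightarrow{\theta}U_{I'}$$
such that $f_{I'}\theta=0$ and $\theta\lambda$ is $\delta_I$ followed by the inclusion $U_I\to U_{I'}$. Write $\theta=\delta_{I'}\mu$.

The inclusions $U_I\to U_{I'}$ and $V_I\to V_{I'}$ extend to a morphism of triangles with third component $w:W_I\to W_{I'}$. We have $\delta_{I'}(w[-1]-\mu\lambda)=0$. So $w-(\mu\lambda)[1]$ factors through $V_{I'}$. Thus $w$ factors through a finite direct sum of objects $G^lB$.

The map $w$ is compatible with the maps $v_l$ for $l\in I$. By (9), it is invertible on each of $\omega_0,\dots,\omega_m$. Now $\Omega$ is the union of the consecutive windows $(G^la,G^{l+1}a]\subseteq\omega_l$, for $0\le l<m$, and $\omega_m$. By the five lemma, $w_\Omega$ is invertible.

It follows that $Z$ is a summand of a direct sum of objects $(G^lB)_\Omega$. By Krull–Schmidt, $Z_0\mid(G^lB)_\Omega$ for a single $l$.

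Since $G$ is ascending, there is $n$, independent of $m$, such that $G^jB\in\mathcal D_{>b}$ for $j\ge n$ and $G^jB\in\mathcal D_{\le a}$ for $j\le-n$. By (10), $l<n$ and $l-m>-n$. So $m<2n$. But $m$ was arbitrary, a contradiction. ∎

## 6. Proof of Theorem A

A *module* over an additive category is a contravariant additive functor to abelian groups. The category has weak kernels exactly when all kernels of maps between representable modules are finitely generated. In that case the finitely presented modules are closed under kernels, cokernels and extensions.

**Lemma 6.1.** *For $p\ge1$, $\mathcal D/F$ has weak kernels if and only if $\mathcal D/F^p$ does.*

*Proof.* The restriction of $\operatorname{Hom}_{\mathcal D/F}(-,Y)$ to $\mathcal D/F^p$ is represented by $\bigoplus_{0\le r<p}F^rY$. So a $\mathcal D/F$-module is finitely generated if and only if its restriction is. This proves "if".

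Conversely, let $f$ be a morphism of $\mathcal D/F^p$. Sorting components by their degree modulo $p$ shows that $\ker\operatorname{Hom}_{\mathcal D/F^p}(-,f)$ is a summand of the restriction of $\ker\operatorname{Hom}_{\mathcal D/F}(-,f)$. This proves "only if". ∎

### Equivalence of (a), (b) and (c)

The components of the graph of simples decompose $\mathcal D$ into finitely many blocks, each again of the form in Theorem A. A power of $F$ preserves every block. By Lemma 6.1 we may assume that $\mathcal D$ is connected. By Lemma 2.4 we may then assume that $F$ is ascending.

**(c)⇒(b).** If (b) fails, Propositions 4.5 and 5.1 show that some $\mathcal D/F^p$ does not have weak kernels. Apply Lemma 6.1.

**(b)⇒(a).** This is Proposition 3.2.

**(a)⇒(b).** Every indecomposable $X$ lies in a shift of $\mathcal H$, and $A$ is a finite sum of such objects. Since $H^j(X)=\operatorname{Hom}(A,X[j])$ and $\mathcal H$ is hereditary, the amplitudes are bounded.

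**(b)⇒(c).** The functor $F$ changes infima by a bounded amount, and $\inf F^lX\to\pm\infty$ as $l\to\pm\infty$. By (b), there is $t$ such that every indecomposable has an $F$-translate in $\mathcal D_{(0,t]}$. So every object of $\mathcal D/F$ is isomorphic to one in $\mathcal D_{(0,t]}$.

Let $f:U\to V$ be a morphism of $\mathcal D/F$. By (1), there is $n$ with $\operatorname{Hom}(\mathcal D_{(0,t]},F^lU)=0$ for $|l|>n$. For large $n'$, the translates of the components of $f$ define a map
$$\bigoplus_{|l|\le n}F^lU\longrightarrow\bigoplus_{|l|\le n'}F^lV$$
in $\mathcal D$. Let $T$ be its fibre. The induced morphism $T\to U$ of $\mathcal D/F$ is killed by $f$, and it has the weak kernel property against all objects of $\mathcal D_{(0,t]}$. So it is a weak kernel of $f$.

### Comparison with a hull

**Proposition 6.2.** *Let $\mathcal T$ be an essentially small triangulated category, $\mathcal O=\mathcal T/F$ an orbit category, and $\mathcal C$ a hull. Suppose that $\mathcal O$ has weak kernels, and that representable modules are injective among finitely presented $\mathcal O$-modules. Then every object of $\mathcal C$ is a summand of an object of $\mathcal O$.*

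*Proof.* We may assume that $\mathcal C$ is idempotent complete [BS]. It suffices to show that the closure $\operatorname{add}\mathcal O$ of $\mathcal O$ under summands is closed under cones. Let $W$ be the cone of a morphism in $\operatorname{add}\mathcal O$. By the long exact sequence, $H=\operatorname{Hom}_{\mathcal C}(-,W)|_{\mathcal O}$ is finitely presented.

The restriction of $H$ to $\mathcal T$ is cohomological. It is therefore flat, that is, a filtered colimit of representables [Kr, Lemma 2.7]. Inducing it back to $\mathcal O$ gives a flat module. This induced module is $H\otimes k[z^{\pm1}]$, where a morphism $\varphi$ of degree $l$ acts as $H(\varphi)z^l$. The exact sequence
$$0\to H\otimes k[z^{\pm1}]\xrightarrow{z-1}H\otimes k[z^{\pm1}]\to H\to0$$
shows that $H$ has flat dimension at most one.

The kernel of a surjection from a representable module onto $H$ is thus flat and finitely presented. So it is a summand of a representable module. By the injectivity hypothesis, the surjection splits.

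Consequently there are $W'\in\operatorname{add}\mathcal O$ and a map $W'\to W$ that is inverted by $\operatorname{Hom}(X,-)$ for every $X\in\mathcal O$. Since $\mathcal O$ is stable under shifts and generates $\mathcal C$, this map is an isomorphism. ∎

**(c)⇒(d).** Put $\mathcal O=\mathcal D/F$, and let $\nu$ be the Serre functor of $\mathcal D$. Hom-finiteness gives
$$\operatorname{Hom}_{\mathcal O}(-,\nu X)\cong\operatorname{Hom}_{\mathcal O}(X,-)^*.$$
The pairing is composition followed by the Serre trace on the component of degree zero. So representable $\mathcal O$-modules are injective.

If $X$ is indecomposable in $\mathcal D$, then $\operatorname{End}_{\mathcal O}X$ is a finite-dimensional $\mathbb Z$-graded algebra whose degree zero part is local. Such an algebra is local [GG]. Hence $\mathcal O$ is Krull–Schmidt and its idempotents split. Proposition 6.2 now gives (d).

The implications (d)⇒(e)⇒(c) are immediate. This proves Theorem A. ∎

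## 7. The three applications

### Proof of Corollary B

The cluster category $\mathcal C_A$ is a hull of $D^b(\operatorname{mod}A)/\nu[-2]$. It is Hom-finite when $A$ is $\tau_2$-finite [A]. Apply Theorem A. ∎

For the other two corollaries we may assume that $A$ is basic. Infinite global dimension is handled with an oriented cycle, in the spirit of [AO, S1].

**Lemma 7.1.** *If $A$ has infinite global dimension, there are $p\ge1$, pairwise orthogonal primitive idempotents $e_i$ for $i\in\mathbb Z/p$, and nonzero elements $a_i\in e_{i+1}(\operatorname{rad}A)e_i$ with $a_ia_j=0$ for all $i,j$.*

*Proof.* An infinite minimal projective resolution yields a cycle of nonzero radical maps between indecomposable projectives. Choose a shortest such cycle. If its length is at least two, consecutive composites vanish by minimality. If its length is one, replace the map by its last nonzero power. ∎

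### Proof of Corollary C

Let $K_n(\operatorname{Inj}A)$ be the homotopy category of $n$-periodic complexes of injective modules. By [L, Theorem 1], its compact objects form a hull of $\mathcal O=D^b(\operatorname{mod}A)/[n]$. The embedding sends a complex with injective resolution $B$ to a periodic complex with underlying complex $\bigoplus_lB[nl]$.

If $A$ has finite global dimension, then $\mathcal O$ is Hom-finite and Theorem A applies. Piecewise hereditary algebras have finite global dimension. So it remains to show that $\mathcal O$ admits no triangulated structure when the global dimension is infinite.

Lemma 7.1 and the Nakayama equivalence give a $p$-periodic complex $E$ of indecomposable injectives. All its differentials are nonzero and non-invertible. Define an $n$-periodic complex $W$ by
$$W^j=\bigoplus_{i\in\mathbb Z/np,\ \ i\equiv j\ (\mathrm{mod}\ n)}E^i,$$
with the induced differential. Its underlying complex has $E$ as a summand. Its terms are finite-dimensional, so $W$ is compact in $K_n(\operatorname{Inj}A)$.

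Suppose that $\mathcal O$ is triangulated. Then the hypotheses of Proposition 6.2 hold, by Freyd's theorem that finitely presented modules over a triangulated category form a Frobenius abelian category [F]. So, up to homotopy, $E$ is a summand of $\bigoplus_lB[nl]$ with $B$ bounded below.

Take chain maps $E\to\bigoplus_lB[nl]\to E$ whose composite is homotopic to the identity. The composite is invertible in degree zero, since $E$ has radical differentials. The image of $E^0$ lies in a finite subsum. Inserting the projection onto that subsum gives a chain map $\varphi:E\to E$ with $\varphi^0$ invertible and $\varphi^j=0$ for $j\ll0$.

Each $\operatorname{End}E^j$ is local, and $\varphi^{j+1}d^j=d^j\varphi^j$ with $d^j\ne0$. So if $\varphi^j$ is nilpotent, then $\varphi^{j+1}$ is not invertible and is therefore nilpotent. By induction $\varphi^0$ is nilpotent, a contradiction. ∎

### Proof of Corollary D

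Write $T=T(A)$. Suppose first that $A$ has finite global dimension. Happel's theorem [H] identifies $D^b(\operatorname{mod}A)$ with the stable category of graded $T$-modules. Let $F$ be the degree shift.

Forgetting the grading embeds the orbit category fully faithfully in the Hom-finite category $\underline{\operatorname{mod}}\,T$. The image contains the simple modules, so $\underline{\operatorname{mod}}\,T$ is a hull. Projective modules and summands of gradable modules are gradable [GG]. Hence this embedding is dense exactly when all modules are gradable. Theorem A applies.

Now suppose that $A$ has infinite global dimension. We construct a non-gradable module. Take $e_i,a_i$ from Lemma 7.1 and put $d=\sum a_i$. For $x\in A$, let $x(i)\in k$ be the scalar by which $x$ acts on the simple module at $e_i$.

Choose $\lambda\in A^*$ supported on the Peirce components $e_{i+1}Ae_i$, with $\lambda(a_i)=1$ and with $\lambda$ vanishing on
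$$\operatorname{rad}(e_{i+1}Ae_{i+1})\,a_i+a_i\operatorname{rad}(e_iAe_i).$$
This is possible because, by nilpotence, $a_i$ does not lie in that subspace. Then
$$\lambda(xa_i)=x(i+1),\qquad\lambda(a_ix)=x(i).$$

For $t\in k^\times$, put $M_t=T/(d+t\lambda)T$. These modules are the twists of $M_1$ by the automorphisms of $T$ that rescale $A^*$. If $M_1$ is gradable, they are all isomorphic. Their presentations $T\to T$ are then isomorphic too. So, for each $t$, there are units $x=x_0+x_1$ and $y=y_0+y_1$ of $T$, written by degree, with
$$(d+t\lambda)x=y(d+\lambda).$$

In degree zero this says $dx_0=y_0d$. Applying $\lambda$ to the component in $e_{i+1}Ae_i$ gives $x_0(i)=y_0(i+1)$.

In degree one it says $t\lambda x_0+dx_1=y_0\lambda+y_1d$. Evaluating at $a_i$ and using $da_i=a_id=0$ gives $t\,x_0(i+1)=y_0(i)$.

All these scalars are nonzero. Multiplying over $i$ gives $t^p=1$. This cannot hold for all $t\in k^\times$, so $M_1$ is not gradable. ∎
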